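\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}\enspace}

\title{Existence and Uniqueness of Steady Cat's-Eye Flows\\ of Arbitrary Amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the symmetric, monotone, steady periodic rows of co-rotating vortices whose streamfunction solves $-\Delta u=f(u)$ in the plane. The function $f$ is nonnegative and nondecreasing but otherwise arbitrary, and it may have jumps. We first bound the period by an energy inequality for the horizontal slope. This gives a row with any prescribed values $M>m$ of the streamfunction at the centers and saddles, provided that $f$ is not constant below $M$. We next compare the nodal domains of two rows and show that $(M,m)$ determines the row and its period. Thus Stuart's explicit family has a counterpart for every such $f$. Finally, we apply the result to uniform vorticity. Up to scaling, the rows then form a single curve. It leaves Rayleigh's flat layer at the neutral wavelength, passes through exactly one state of touching vortices, which have right-angled corners, and ends at a row of point vortices. This establishes the family computed in 1981 by Pierrehumbert and Widnall and by Saffman and Szeto.
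\end{abstract}

\noindent\textbf{Key words.} steady Euler flows, cat's eyes, vortex patches, nodal domains, uniqueness

\noindent\textbf{MSC codes.} 35Q31, 35J61, 35R35, 76B47

\section{Problem and main conclusions}

We consider a layer of vorticity between two opposed streams of an ideal fluid. Such a layer tends to roll up into a periodic row of co-rotating vortices. The steady rows are known as cat's-eye flows, or billows. Each period contains one center and one saddle, and the difference of the streamfunction between these points measures the amplitude. We wish to describe all symmetric rows with a given relation between vorticity and streamfunction. Does a shear layer carry rows of every amplitude? Do these rows form one family, or can there be further branches?

For the hyperbolic-tangent layer, Stuart \cite{Stuart} found an explicit family of rows by solving Liouville's equation. Eremenko, Gui, Li and Xu \cite{EGLX} classified the entire solutions of that equation which are bounded above. Lin and Zeng \cite{LinZeng} obtained small cat's eyes near other shear flows in a channel by local bifurcation. For a layer of uniform vorticity, Rayleigh \cite{Rayleigh} determined the neutral wavelength. Pierrehumbert and Widnall \cite{PW} and Saffman and Szeto \cite{SS} then computed a family that joins this layer to a row of point vortices. Along it the layer pinches and breaks into separate patches. Near point vortices, periodic arrays of small patches can be constructed by perturbation, as Garc\'ia \cite{Garcia} did for the K\'arm\'an street.

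At large amplitude, Hassainia, Masmoudi and Wheeler \cite{HMW} obtained global curves of rotating patches. Garc\'ia and Haziot \cite{GH} treated pairs of patches, and Oikonomou and Walsh \cite{OW} treated periodic arrays of hollow vortices. These curves consist of regular solutions and are not continued through a change of topology. Singular states have been constructed separately. Huang and Tong \cite{HT} and Choi, Jeong and Sim \cite{CJS} obtained a touching counter-rotating pair, and Huang, Tong and Zheng \cite{HTZ} obtained rotating patches with right-angled corners.

We know of no proof that the family of \cite{PW,SS} exists, and of no global description of the rows for a general shear layer. We settle both problems in the class of symmetric monotone rows. For every nonnegative nondecreasing vorticity function, the values of the streamfunction at the center and the saddle are global coordinates on this class. In particular, for uniform vorticity there is one curve of solutions. It continues through the change of topology and has no side branches or detached components in the class.

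Three points require new arguments. First, the period is an unknown and must be bounded. The horizontal slope has a fixed sign on a half-period, so it gives an energy inequality there. A very long row of bounded amplitude would be close to a shear layer, for which the inequality fails. Second, two rows with the same center and saddle values could have different periods, and then their difference is not periodic. We form two differences, aligning first the centers and then the saddles. They are ordered, and this forces a nodal domain of one of them to surround the point at which it vanishes. Horizontal and vertical sliding exclude such a domain. Third, the difference satisfies a Schr\"odinger equation whose potential is unbounded when $f$ has a jump. If the jump lies on the separatrix, the potential is critical at the saddle. The logarithmic growth of the strain at a corner supplies the small factor needed in this case.

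\subsection{The streamfunction formulation}

A streamfunction $u$ gives the velocity $(u_y,-u_x)$ and the vorticity $\omega=-\Delta u$. The flow is a steady solution of the Euler equations if
\begin{equation}\label{eq_main}
-\Delta u=f(u)\qquad\text{in }\R^2 .
\end{equation}

\begin{definition}\label{def_data}
Fix a nonconstant nondecreasing function $f:\R\to[0,\infty)$. Let $\nu$ be its Stieltjes measure, and set
\[
f_-=\lim_{t\to-\infty}f(t),\qquad M_*=\sup\{t:f(t)=f_-\},
\]
with $M_*=-\infty$ if this set is empty. For $\ell>0$ write $k=\pi/\ell$ and $\Sigma_\ell=[0,\ell]\times[0,\infty)$.
\end{definition}

Thus $M>M_*$ means that $\nu((-\infty,M))>0$. In this case $f$ is positive near $M$.

\begin{definition}\label{def_billow}
A \emph{billow} is a pair $(\ell,u)$ with $\ell>0$ and $u\in C^1(\R^2)$ such that $u$ solves \eqref{eq_main} in distributions, is even in $x$ and in $y$, has period $2\ell$ in $x$, and satisfies
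\begin{equation}\label{eq_billow}
u_x\le0,\quad u_y\le0\quad\text{on }\Sigma_\ell,\qquad M:=u(0,0)>m:=u(\ell,0).
\end{equation}
We call $M$ the \emph{center value} and $m$ the \emph{saddle value}. The set of billows carries the topology of $\R\times C^1_{\loc}(\R^2)$.
\end{definition}

No condition is imposed at infinity. Lemma~\ref{lem_basic} shows that the streamlines with $m<u<M$ are closed, while those with $u<m$ are periodic graphs. For $f(u)=e^u$, Stuart's solutions are
\[
u=\log\frac{2k^2(1-\rho^2)}{(\cosh ky-\rho\cos kx)^2},\qquad
2k^2=e^{(M+m)/2},\qquad \rho=\tanh\frac{M-m}4 .
\]

\subsection{Shear layers and the neutral mode}

\begin{definition}\label{def_shear}
Let $M>M_*$, and suppose that $f$ is Lipschitz on some interval $(M-\eta_0,M)$. The \emph{shear layer} with center value $M$ is the even function $u_0(y)$, strictly decreasing for $y>0$, with
\[
u_0(0)=M,\qquad (u_0')^2=2\int_{u_0}^Mf(t)\,dt .
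\]
Put $U=-u_0'$. For $h<M$ let $Y_0(h)>0$ solve $u_0(Y_0)=h$, and define
\begin{equation}\label{eq_mu0}
\mu_0=\int_{(-\infty,M)}\frac{\delta_{Y_0(h)}+\delta_{-Y_0(h)}}{U(Y_0(h))}\,d\nu(h).
\end{equation}
The \emph{neutral wave number} $k_0>0$ is given by
\begin{equation}\label{eq_k0}
-k_0^2=\min\Big\{\int_\R(\phi')^2\,dy-\int_\R\phi^2\,d\mu_0:\ \phi\in H^1(\R),\ \|\phi\|_2=1\Big\}.
\end{equation}
\end{definition}

The measure $\mu_0=-U''/U$ is positive, finite and nonzero, so the minimum is attained and negative. Its minimizer solves Rayleigh's equation with zero phase speed. Conversely, let $U$ be any odd Lipschitz velocity profile that is nondecreasing and concave on $y>0$ and is not linear. Then $f(u_0)=U'$ defines a function of the type in Definition~\ref{def_data}, after a constant extension beyond $M$. The local Lipschitz condition holds if $U''/U$ is bounded near $y=0$.

\subsection{Main results}

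\begin{theorem}\label{thm_main}
Let $M>m$. A billow with center value $M$ and saddle value $m$ exists if and only if $M>M_*$, and it is then unique. The map $(\ell,u)\mapsto(M,m)$ is a homeomorphism from the set of billows onto
\[
\{(M,m)\in\R^2:\ M>\max(m,M_*)\}.
\]
\end{theorem}

\begin{theorem}\label{thm_ends}
Fix $M>M_*$, and let $(\ell_m,u_m)$ be the billow with values $(M,m)$. Then $\ell_m\to\infty$ as $m\to-\infty$. Under the hypothesis of Definition~\ref{def_shear}, as $m\uparrow M$, the functions $u_m$ converge in $C^1_{\loc}$ to the shear layer with center value $M$, and $\ell_m\to\pi/k_0$.
\end{theorem}

Uniform vorticity corresponds to $f=\mathbf 1_{(0,\infty)}$, for which $M_*=0$. Replacing $u$ by $M^{-1}u(\sqrt M\,\cdot)$, we may take $M=1$.

\begin{theorem}\label{thm_patch}
Let $f=\mathbf 1_{(0,\infty)}$. Up to scaling, the billows form a single continuous curve, with $M=1$ and parameter $m\in(-\infty,1)$. The vortex region $D_m=\{u>0\}$ has the following properties.
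\begin{enumerate}
\item As $m\uparrow1$, it converges to the strip $|y|<\sqrt2$. The ratio of the period to the thickness tends to $2\pi/\kappa$, where $\kappa=1+e^{-\kappa}$.
\item For $0<m<1$, it is a connected layer between two periodic $C^1$ graphs.
\item For $m=0$, it is a row of patches that touch at the saddles. Each patch has a right-angled corner at both contact points and a $C^1$ boundary elsewhere.
\item For $m<0$, it is a row of $C^1$ Jordan domains with disjoint closures.
\item As $m\to-\infty$, the period tends to infinity and the central patch converges to the disk of radius $2$. After rescaling to unit period and unit circulation per patch, the vorticity converges to a row of point vortices.
\end{enumerate}
\end{theorem}

\section{Nodal structure of a billow}

In this section we obtain strict monotonicity and determine the behavior of a billow at infinity and at the saddle. A bar denotes the mean over one period in $x$.

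\subsection{The periodic potential and strict monotonicity}

\begin{definition}\label{def_potential}
Let $\K_\ell(b)$ be the set of measurable functions $0\le\omega\le b$ on $\R^2$ that are even in each variable, $2\ell$-periodic in $x$, and nonincreasing in each variable on $\Sigma_\ell$. Set
\begin{equation}\label{eq_potential}
\begin{aligned}
G(x,y)&=-\frac1{4\pi}\log\big(1-2e^{-k|y|}\cos kx+e^{-2k|y|}\big),\\
\G\omega&=G*\omega-\int_0^{|y|}(|y|-t)\,\overline\omega(t)\,dt ,
\end{aligned}
\end{equation}
where the convolution is taken over one period strip. For $\sigma\ge0$, a \emph{$\sigma$-billow} is a pair as in Definition~\ref{def_billow} with \eqref{eq_main} replaced by
\begin{equation}\label{eq_forced}
-\Delta u=f(u)+\sigma k^2\cos kx .
\end{equation}
\end{definition}

The kernel $G$ has zero mean in $x$, and $G$ and $\nabla G$ are integrable over a period strip. Moreover $-\Delta(G*\omega)=\omega-\overline\omega$. Hence $\G\omega\in C^1$, and by scaling
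\begin{equation}\label{eq_Gbounds}
-\Delta\G\omega=\omega,\qquad |G*\omega|\le Cb\ell^2,\qquad|\nabla G*\omega|\le Cb\ell .
\end{equation}
We use the minimum principle for superharmonic functions that are bounded below in a strip or a half-plane. It requires no condition at infinity.

\begin{lemma}\label{lem_potential}
If $\omega\in\K_\ell(b)$ and $\Psi=\G\omega$, then $-\Psi_x$ is nonnegative and superharmonic in $0<x<\ell$, and $-\Psi_y$ is nonnegative and superharmonic in $y>0$.
\end{lemma}
\begin{proof}
Superharmonicity follows from the signs of the distributions $\omega_x$ and $\omega_y$. Each function vanishes on the boundary of its region by symmetry. Both are bounded below by \eqref{eq_potential} and \eqref{eq_Gbounds}, so the minimum principle applies.
\end{proof}

\begin{lemma}\label{lem_basic}
Let $(\ell,u)$ be a $\sigma$-billow. Then $u_x<0$ for $0<x<\ell$, every level set of $u$ has measure zero, and
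\begin{equation}\label{eq_rep}
u=\G f(u)+\sigma\cos kx+\mathrm{const}.
\end{equation}
If $M>M_*$, then there are positive constants $c$ and $c_R$ such that, on $\Sigma_\ell$,
\begin{equation}\label{eq_hopf}
-u_y\ge c\min(y,1),\qquad -u_x\ge c_R\min(x,\ell-x)\quad\text{for }y\le R .
\end{equation}
If $\sigma=0$, then $M>M_*$ and
\begin{equation}\label{eq_far}
M-m\le Cf(M)\ell^2,\qquad \lim_{y\to\infty}\max_x|u(x,y)-\overline u(y)|=0 .
\end{equation}
\end{lemma}
\begin{proof}
We have $\omega=f(u)\in\K_\ell(f(M))$. By \eqref{eq_forced}, the nonnegative function $-u_x$ is superharmonic in $0<x<\ell$. It is not identically zero because $M>m$. It is therefore positive, the level sets are null, and Hopf's barrier gives the second bound in \eqref{eq_hopf}.

Averaging \eqref{eq_forced} gives $\overline u''=-\overline\omega$, so $\overline u=O(1+y^2)$. Since $u\le M$, the mean of $|u|$ satisfies the same bound. The function $u-\G\omega-\sigma\cos kx$ is harmonic, even and periodic. Its $n$th Fourier coefficient is a multiple of $\cosh nky$ and grows at most quadratically. This proves \eqref{eq_rep}.

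Suppose $M>M_*$. Then $\omega>0$ near the origin, so $\overline u'<0$ for $y>0$. The nonnegative superharmonic function $-u_y$ is thus positive in $y>0$. Hopf's barrier and periodicity give the first bound in \eqref{eq_hopf} for $y\le1$, and the minimum principle extends it to $y\ge1$.

Now let $\sigma=0$. If $M\le M_*$, then $\omega=f_-$ almost everywhere, and \eqref{eq_rep} makes $u$ independent of $x$. This contradicts $M>m$. The first part of \eqref{eq_far} follows from \eqref{eq_Gbounds}. By \eqref{eq_hopf}, $u\to-\infty$ and $\omega\to f_-$ uniformly as $y\to\infty$. Hence $u-\overline u=G*(\omega-f_-)\to0$.
\end{proof}

Since the level sets are null, the values of $f$ at its countably many jumps play no role. From now on we take $f$ left-continuous, so that
\begin{equation}\label{eq_layer}
f(u)=f_-+\int\mathbf 1_{\{u>h\}}\,d\nu(h).
\end{equation}
Every $\sigma$-billow belongs to $W^{2,p}_{\loc}$ for all $p<\infty$. If $M>M_*$, then by \eqref{eq_hopf} its only critical points are $(n\ell,0)$, $n\in\mathbb Z$.

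\subsection{A vorticity jump on the separatrix}

Overman \cite{Overman} predicted right angles at the corners of steady patches. Singularities of this type were constructed and analyzed for the unstable obstacle problem by Andersson and Weiss \cite{AW} and by Andersson, Shahgholian and Weiss \cite{ASW}. The signs in \eqref{eq_hopf} allow a short direct proof for general $f$.

\begin{proposition}\label{prop_corner}
Let $(\ell,u)$ be a billow with $j=\nu(\{m\})>0$, and write $z=(x-\ell)+iy=re^{i\theta}$. There is a real function $a$ such that, as $r\to0$,
\begin{equation}\label{eq_corner}
u_x-iu_y=a(r)z+O(r),\qquad a(r)\sim\frac j\pi\log\frac1r .
\end{equation}
Near the saddle, $\{u=m\}$ consists of four arcs. They are $C^1$ up to $z=0$ and tangent there to the diagonals.
\end{proposition}
\begin{proof}
Fix $R<\ell$. The vorticity $\omega=f(u)$ is even in $z$, so on $|z|<R$ the function $u$ differs from
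\[
-\frac1{4\pi}\int_{|\zeta|<R}\log\Big|1-\frac{z^2}{\zeta^2}\Big|\,\omega(\zeta)\,dA(\zeta)
\]
by an even harmonic function. Consequently
\[
u_x-iu_y=\frac1{2\pi}\int_{|\zeta|<R}\frac{z\,\omega(\zeta)}{\zeta^2-z^2}\,dA(\zeta)+O(r).
\]
The region $|\zeta|<2r$ contributes $O(r)$. Outside it, $z/(\zeta^2-z^2)=z/\zeta^2+O(r^3/|\zeta|^4)$. Using also the evenness in $y$, we obtain the first formula in \eqref{eq_corner} with
\[
a(r)=\frac1{2\pi}\int_r^RI(\rho)\frac{d\rho}\rho,\qquad I(\rho)=\int_0^{2\pi}\omega(\rho e^{i\theta})\cos2\theta\,d\theta .
\]

On the circle $r=\rho$, the function $u$ decreases strictly in $\theta\in[0,\pi/2]$. A level $h$ that is attained at the angle $\theta_h$ contributes $2\sin2\theta_h\,d\nu(h)$ to $I(\rho)$, by \eqref{eq_layer}. Levels that are not attained contribute nothing. The level $m$ is attained at an angle $\theta(\rho)\in(0,\pi/2)$, and the attained levels shrink to $m$ as $\rho\to0$. Hence
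\begin{equation}\label{eq_I}
0\le I(\rho)-2j\sin2\theta(\rho)\longrightarrow0\qquad(\rho\to0).
\end{equation}
In particular $a(r)$ increases as $r$ decreases.

Suppose that $a$ is bounded. Then $|u_\theta|\le C\rho^2$ on $r=\rho$. By \eqref{eq_hopf}, $u-m\ge c\rho^2$ at $\theta=0$ and $u-m\le-c\rho^2$ at $\theta=\pi/2$. Thus $\theta(\rho)$ stays away from $0$ and $\pi/2$, and \eqref{eq_I} makes $a$ unbounded. This contradiction shows that $a(r)\to\infty$.

Since $I$ is bounded, $|a(t)-a(r)|\le C|\log(t/r)|$. Radial integration now gives
\[
u-m=\tfrac12a(r)r^2\cos2\theta+O(r^2).
\]
It follows that $\theta(\rho)\to\pi/4$, and \eqref{eq_I} yields the asymptotics of $a$. Along each arc of $\{u=m\}$ the direction of $\nabla u$ converges, by \eqref{eq_corner}.
\end{proof}

\section{The period bound and existence}

We now use the signs of the slopes to bound the period. The bound holds for the forced equation \eqref{eq_forced}, and this allows us to construct billows by a fixed-point argument.

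\subsection{The slope inequality and long periods}

For a $\sigma$-billow with $M>M_*$, define a positive measure $\mu$ on the set $\{\nabla u\ne0\}$ by
\begin{equation}\label{eq_mu}
\int\phi\,d\mu=\int\Big(\int_{\{u=h\}}\frac{\phi}{|\nabla u|}\,d\mathcal H^1\Big)d\nu(h).
\end{equation}
For smooth $f$ it is $f'(u)\,dx\,dy$. In general \eqref{eq_layer} gives $\nabla(f(u))=(\nabla u)\mu$ on this set.

\begin{lemma}\label{lem_slope}
If $\phi$ is Lipschitz and has compact support either in $0<x<\ell$ or in $y>0$, then
\begin{equation}\label{eq_slope}
\int\phi^2\,d\mu\le\int|\nabla\phi|^2 .
\end{equation}
\end{lemma}
\begin{proof}
In the strip, $W=-u_x$ is positive and continuous, lies in $H^1_{\loc}$, and satisfies
\begin{equation}\label{eq_W}
-\Delta W=W\mu+\sigma k^3\sin kx\ge W\mu .
\end{equation}
Testing with $\phi^2/W$ gives
\[
\int\phi^2\,d\mu\le\int\nabla W\cdot\nabla(\phi^2/W)\le\int|\nabla\phi|^2.
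\]
In the half-plane we use $W=-u_y$, for which $-\Delta W=W\mu$.
\end{proof}

We shall repeatedly use the following compactness property. A $\sigma$-billow attains its maximum $M$ at the origin. If $M$ and $\sigma k^2$ are bounded along a sequence, Harnack's inequality for $M-u$ and the interior $W^{2,p}$ estimates give a subsequence converging in $C^1_{\loc}(\R^2)$.

\begin{proposition}\label{prop_long}
Let $(\ell_n,u_n)$ be $\sigma_n$-billows with $\sigma_n$ bounded, $\ell_n\to\infty$ and $M_n\to M>M_*$. Suppose that $u_n\to u$ in $C^1_{\loc}$. Then $u(x,y)\to-\infty$ as $x^2+y^2\to\infty$.
\end{proposition}
\begin{proof}
Both $u$ and the bounded nonnegative function $\omega=-\Delta u$ are even and nonincreasing in $|x|$ and $|y|$. Moreover $\omega>0$ near the origin. It suffices to prove the assertion along the two axes. Suppose that $u(x,0)$ is bounded below.

\step{Step 1. The limit is a shear layer.}
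By Harnack's inequality, $u(x+t,y)$ converges locally uniformly, as $t\to\infty$, to a finite function $u_\infty(y)$. On a fixed compact set, $\omega(x,y)\ge\omega(x+t,y)$ for large $t$. Hence $u-u_\infty$ is a nonnegative superharmonic function on $\R^2$. It is constant by Liouville's theorem, and so $u=u_\infty$. This function is even, concave and nonconstant. Thus $u_\infty(0)=M$ and $u_\infty(y)\to-\infty$ as $y\to\infty$.

\step{Step 2. Failure of the slope inequality.}
Choose a compact interval $J\subset(-\infty,M)$ with $\nu(J)>0$, and then $R$ with $u_\infty(R)<\min J$. Put $B=1+\max_{[0,R]}|u_\infty'|$. Fix $x_0>2(R+1)$ and let $Q=[x_0,x_0+1]\times[0,R]$. For large $n$ we have $|\nabla u_n|\le B$ on $Q$, and each level $h\in J$ is attained on every vertical segment of $Q$. The measures \eqref{eq_mu} therefore satisfy $\mu_n(Q)\ge\nu(J)/B$.

Let $\phi$ be the logarithmic cutoff centered at $(x_0,0)$ that equals one up to radius $R+1$ and vanishes beyond radius $x_0/2$. Its support lies in $0<x<\ell_n$ for large $n$. Lemma~\ref{lem_slope} gives
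\[
\frac{\nu(J)}B\le\frac{2\pi}{\log\big(x_0/(2R+2)\big)},
\]
which is false for large $x_0$. Thus $u(x,0)\to-\infty$. Interchanging $x$ and $y$ and using the half-plane case of Lemma~\ref{lem_slope}, we obtain $u(0,y)\to-\infty$.
\end{proof}

\begin{corollary}\label{cor_period}
The half-period is bounded on any set of $\sigma$-billows for which $\sigma$ is bounded, $m$ is bounded below, and $M$ stays in a compact subset of $(M_*,\infty)$.
\end{corollary}
\begin{proof}
Otherwise a subsequence satisfies the hypotheses of Proposition~\ref{prop_long}. Since $u_n(x,0)\ge m_n$, its limit is bounded below on the $x$-axis, a contradiction.
\end{proof}

\subsection{Billows with prescribed center and saddle values}

We iterate the periodic potential on a set of monotone vorticities. A fixed-point argument in a class of monotone profiles was used for the touching pair in \cite{HT}. Here the period is chosen at each step to produce the required amplitude. If it reaches a fixed ceiling, a forcing term supplies the deficit.

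\begin{proposition}\label{prop_existence}
If $M>\max(m,M_*)$, there is a billow with values $(M,m)$.
\end{proposition}
\begin{proof}
By Corollary~\ref{cor_period}, there is $\Lambda>0$ such that every $\sigma$-billow with these values and with $\sigma\le(M-m)/2$ has $\ell<\pi\sqrt\Lambda$. We work at period $2\pi$ and put $\K=\K_\pi(f(M))$. This set is convex. It is compact in $L^1_{\loc}(\R^2)$, since it is closed and its members have locally uniformly bounded variation.

For $\omega\in\K$ let $\Psi=\G\omega$ and $A=\Psi(0,0)-\Psi(\pi,0)\ge0$. Define
\begin{equation}\label{eq_map}
\begin{gathered}
\lambda=\min\Big\{\Lambda,\frac{M-m}A\Big\},\qquad \sigma=\frac{M-m-\lambda A}2,\\
v=M+\lambda\big(\Psi-\Psi(0,0)\big)+\sigma(\cos x-1),
\end{gathered}
\end{equation}
with $\lambda=\Lambda$ if $A=0$. Then $\lambda>0$ and $0\le\sigma\le(M-m)/2$, and $\sigma=0$ unless $\lambda=\Lambda$. We have $v(0,0)=M$ and $v(\pi,0)=m$. By Lemma~\ref{lem_potential}, $v$ is nonincreasing in both variables on $\Sigma_\pi$, so $f(v)\in\K$. The function $-v_x$ is nonnegative, superharmonic and nonzero in $0<x<\pi$. It is therefore positive, and the level sets of $v$ are null.

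If $\omega_n\to\omega$ in $\K$, then $\Psi_n\to\Psi$ locally uniformly. Hence $\lambda_n\to\lambda$, $\sigma_n\to\sigma$ and $v_n\to v$ locally uniformly. Since $f$ has countably many discontinuities, $f(v_n)\to f(v)$ almost everywhere. The map $\omega\mapsto f(v)$ is thus continuous, and the Schauder--Tychonoff theorem gives a fixed point.

At the fixed point put $\ell=\pi\sqrt\lambda$ and $u(x,y)=v(kx,ky)$. This is a $\sigma$-billow with values $(M,m)$. The choice of $\Lambda$ gives $\lambda<\Lambda$, and so $\sigma=0$.
\end{proof}

\section{Comparison of two billows}\label{sec_unique}

Throughout this section $(\ell_1,u_1)$ and $(\ell_2,u_2)$ are \emph{distinct} billows with the same values $(M,m)$, labeled so that $\ell_1\le\ell_2$. We study the nodal domains of two differences and reach a contradiction.

\subsection{The two differences and their potential}

\begin{definition}\label{def_diff}
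Put $\ell=\ell_1$, $s=\ell_2-\ell_1$, $\Sigma=\Sigma_\ell$, $O=(0,0)$ and $S=(\ell,0)$. Set
\[
w_O(x,y)=u_1(x,y)-u_2(x,y),\qquad w_S(x,y)=u_1(x,y)-u_2(x+s,y).
\]
For $Z\in\{O,S\}$ write $w=w_Z=u_1-v$, where $v$ is the corresponding translate of $u_2$. The \emph{axis} is the bottom side of $\Sigma$. The \emph{near side} is the vertical side through $Z$, and the \emph{far side} is the other vertical side. A \emph{nodal domain} is a connected component of $\{w\ne0\}\cap\Sigma$.
\end{definition}

Nodal domains are relatively open in $\Sigma$ and may contain points of its sides. Both $u_1$ and $v$ satisfy \eqref{eq_hopf} on $\Sigma$. They are even about the axis and the near side, and also about the far side if $s=0$. We have
\begin{equation}\label{eq_order}
w_O(O)=w_S(S)=0,\qquad w_O\le w_S\ \text{ on }\Sigma,\ \text{with strict inequality if }s>0 .
\end{equation}
The difference solves
\begin{equation}\label{eq_diff}
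-\Delta w=Vw,\qquad V=\frac{f(u_1)-f(v)}{u_1-v}\ge0,
\end{equation}
where $V=0$ on $\{w=0\}$. The product $Vw$ is bounded, although $V$ need not be.

For a measurable set $E\subset\Sigma$, let $K(E)$ be the supremum of $\int_{L\cap E}V\,d\mathcal H^1$ over all lines $L$ parallel to $e=(1,1)/\sqrt2$. We integrate across these lines and use $\sup_L\phi^2\le\int_L|\phi||\partial_e\phi|$. This gives
\begin{equation}\label{eq_trace}
\int_{E\cap B_\rho}V\le2\rho K(E),\qquad \int_EV\phi^2\le K(E)\int_{\R^2}|\phi||\nabla\phi|
\end{equation}
for every disk $B_\rho$ of radius $\rho$ and every compactly supported Lipschitz function $\phi$.

\begin{lemma}\label{lem_V}
If $E\subset\Sigma\setminus\{O,S\}$ is compact, then $K(E)<\infty$. For $A_r=\{z\in\Sigma:r\le|z-Z|\le2r\}$ we have $rK(A_r)\to0$ as $r\to0$.
\end{lemma}
\begin{proof}
Let $I$ be a segment parallel to $e$, parametrized by arclength $t$ in this direction. Suppose that on $I$ both $u_1$ and $v$ take values in an interval $J$ and have derivative at most $-\beta<0$. We claim that
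\begin{equation}\label{eq_line}
\int_IV\,dt\le\nu(J)/\beta .
\end{equation}
The functions $p=\max(u_1,v)$ and $q=\min(u_1,v)$ also decrease at rate at least $\beta$. For each $h$, the set $I_h=\{q\le h<p\}$ is therefore an interval, and it is empty unless $h\in J$. If its endpoints are $t_1<t_2$, then on $I_h$
\[
|w|=(p-h)+(h-q)\ge\beta(t_2-t)+\beta(t-t_1)=\beta|I_h| .
\]
Thus $\int_{I_h}|w|^{-1}dt\le1/\beta$. By \eqref{eq_layer}, $V=|w|^{-1}\int\mathbf 1_{I_h}\,d\nu(h)$ where $w\ne0$, and \eqref{eq_line} follows.

The first assertion is now a consequence of \eqref{eq_hopf} and a finite covering. A line meets $A_r$ in at most two segments, and by \eqref{eq_hopf} we may take $\beta=cr$ on them. If $Z=O$, we take $J=[M-Cr,M)$, and $\nu(J)\to0$. If $Z=S$, we take $J=[m-Cr,m+Cr]$, and $\nu(J)\to\nu(\{m\})$. This suffices unless $\nu(\{m\})>0$. In that case Proposition~\ref{prop_corner}, applied to both billows, allows $\beta=cr\log(1/r)$.
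\end{proof}

We use the unique continuation theorem of Sawyer \cite{Sawyer} in the following form. Let $\Omega\subset\R^2$ be open and connected, and let $V\ge0$ satisfy
\begin{equation}\label{eq_kato}
\lim_{\rho\to0}\ \sup_{z\in E}\int_{|\zeta-z|<\rho}V(\zeta)\log\frac1{|\zeta-z|}\,dA(\zeta)=0
\end{equation}
for each compact $E\subset\Omega$. If $w\in W^{2,1}_{\loc}(\Omega)$ satisfies $|\Delta w|\le V|w|$ and vanishes on a nonempty open subset, then $w=0$ in $\Omega$.

\begin{lemma}\label{lem_signs}
The function $w$ takes both signs in every neighborhood of $Z$ in $\Sigma$. It does not vanish identically on the near side.
\end{lemma}
\begin{proof}
Let $\Omega$ be the open vertical strip of width $2\ell$ centered at $Z$, with $Z$ removed. By Lemma~\ref{lem_V}, \eqref{eq_trace} and reflection, $V$ satisfies \eqref{eq_kato} in $\Omega$. If $w=0$ in $\Omega$, then $v_x=0$ on the far side. This forces $s=0$ by Lemma~\ref{lem_basic}, and then the billows coincide. Hence $w$ vanishes on no open subset of $\Omega$.

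If $w\ge0$ near $Z$, then $w$ is superharmonic there by \eqref{eq_diff}. It attains its minimum at $Z$ and so vanishes near $Z$, which is impossible. The case $w\le0$ is the same.

Suppose that $w=0$ on the near side. By evenness $w_x=0$ there as well. Replacing $w$ by zero on one half of $\Omega$ gives another $W^{2,p}_{\loc}$ solution of \eqref{eq_diff}. Sawyer's theorem and evenness then give $w=0$ in $\Omega$, a contradiction.
\end{proof}

\subsection{Nodal domains and the corner}

The next lemma uses the sliding method of Berestycki and Nirenberg \cite{BN}. For the linearized Dirichlet problem, the signs of the two slopes were used to locate nodal lines by Damascelli, Grossi and Pacella \cite{DGP}.

\begin{lemma}\label{lem_sliding}
Let $P$ be a nodal domain of $w=w_Z$.
\begin{enumerate}
\item Suppose that $P$ is bounded, or that $w\to0$ uniformly as $y\to\infty$. If $P$ misses the axis, then $s>0$ and $P$ meets the far side. Moreover, in this case $w>0$ on $P$ if $Z=O$, and $w<0$ on $P$ if $Z=S$.
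\item If $P$ is bounded and misses the far side, then it meets both the axis and the near side.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p$ be whichever of $u_1,v$ is larger on $P$, and let $q$ be the other.

\step{Step 1. Vertical sliding.}
Assume the hypotheses of (1). By \eqref{eq_hopf}, the equation $p(x,y+\tau)=q(x,y)$ defines a continuous function $\tau>0$ on $P$, and $\tau\to0$ whenever $w\to0$. Hence $\tau$ attains its maximum $\tau_0$ on a nonempty compact set $E\subset P$. The function
\[
g(x,y)=q(x,y)-p(x,y+\tau_0)
\]
is nonnegative on $P$ and vanishes there exactly on $E$. It is superharmonic in the interior of $P$, since $f$ is nondecreasing.

Let $z_0\in E$. By assumption $z_0$ is not on the axis. If $s=0$, or if $z_0$ is not on the far side, then $g$ vanishes near $z_0$ by the strong minimum principle. Here we use evenness when $z_0$ lies on a vertical side. The nonempty compact set $E$ cannot be open in $\Sigma$. Therefore $s>0$, and some $z_0\in E$ lies on the far side.

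On that side $\partial_xu_1=0$ and $v_x<0$. If $Z=O$, the far side is $x=\ell$ and $g_x(z_0)\le0$, which forces $q=v$. If $Z=S$, the far side is $x=0$ and $g_x(z_0)\ge0$, which forces $p=v$. This proves (1).

\step{Step 2. Horizontal sliding.}
Under the hypotheses of (2), $P$ meets the axis by (1). Suppose that it misses both vertical sides. Moving to the right from $(x,y)\in P$, we reach a point of $\Sigma$ at which $p=q<q(x,y)$. Hence $p(x+\tau,y)=q(x,y)$ defines a continuous function $\tau$ on $P$ with $0<\tau<\ell-x$. By \eqref{eq_hopf} it tends to zero with $w$, so it attains its maximum $\tau_0$ on a compact set $E\subset P$.

Near any point of $E$, the function $q(x,y)-p(x+\tau_0,y)$ is nonnegative and superharmonic. Here we use evenness in $y$ if the point lies on the axis. This function vanishes at the point and therefore near it. Thus $E$ is open in $\Sigma$, a contradiction.
\end{proof}

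\begin{lemma}\label{lem_finite}
A compact set $F\subset\Sigma$ that misses the far side contains only finitely many nodal domains.
\end{lemma}
\begin{proof}
We show that these domains have a positive lower bound on their area. Use a complex coordinate $z$ centered at $Z$, and write $B_\rho=\{|z|<\rho\}$. Constants denoted by $C$ are absolute. Given a small $\eps>0$, choose $R<\ell/4$ such that $rK(A_r)\le\eps$ for $r\le2R$.

\step{Step 1. Circular means near the corner.}
We prove that
\begin{equation}\label{eq_mean}
\Big|\frac1{2\pi}\int_0^{2\pi}w(\rho e^{i\theta})\,d\theta\Big|\le C\eps\max_{|z|=\rho}|w|\qquad(0<\rho\le2R).
\end{equation}
Since $w$ is $C^1$ and vanishes at $Z$, the number $N=\sup_{B_\rho}|w|/|z|$ is finite. Set
\[
\Phi(z)=-\frac1{4\pi}\int_{B_\rho}\log\Big|1-\frac{z^2}{\zeta^2}\Big|\,V(\zeta)w(\zeta)\,dA(\zeta).
\]
The function $Vw$ is bounded and even, so $-\Delta\Phi=Vw$ in $B_\rho$ and $\Phi(0)=0$.

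By \eqref{eq_trace} and reflection, the integral of $V$ over the part of the annulus $r\le|\zeta|\le2r$ in any disk of radius $t$ is at most $C\eps t/r$. It follows that
\[
\int_{r\le|\zeta|\le2r}\Big|\log\Big|1-\frac{z^2}{\zeta^2}\Big|\Big|\,V\,dA\le
\begin{cases}
C\eps|z|^2/r^2,&r\ge2|z|,\\
C\eps\big(1+\log(2|z|/r)\big),&r<2|z|.
\end{cases}
\]
On this annulus $|w|\le2Nr$. Summing over $r=2^{-n}\rho$, $n\ge1$, gives $|\Phi(z)|\le C\eps N|z|$.

The harmonic function $w-\Phi$ vanishes at the center. It is therefore bounded by $C|z|/\rho$ times its maximum modulus on the circle. Hence
\[
N\le C\eps N+C\rho^{-1}\max_{|z|=\rho}|w| ,
\]
and we absorb the first term on the right. The mean of $w$ on the circle equals that of $\Phi$, whose modulus is at most $C\eps N\rho$. This proves \eqref{eq_mean}.

\step{Step 2. Energy of a small nodal domain.}
Let $P\subset F$ be a nodal domain. Extend $\phi=w\mathbf 1_P$ evenly across the axis and the near side, and then by zero. The result is Lipschitz and compactly supported. Testing \eqref{eq_diff} with it gives $\int|\nabla\phi|^2=\int V\phi^2$.

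We apply \eqref{eq_trace} on each dyadic annulus in $B_R$, after multiplying $\phi$ by a cutoff at that scale. Outside $B_R$ we use \eqref{eq_trace} and the inequality $\|\phi\|_2\le C|P|^{1/2}\|\nabla\phi\|_2$. Together these give
\[
\int V\phi^2\le C\eps\int_{B_{2R}}\Big(|\nabla\phi|^2+\frac{\phi^2}{|z|^2}\Big)
+CK(F\setminus B_R)\,|P|^{1/2}\int|\nabla\phi|^2 .
\]
All the integrals are finite, and $K(F\setminus B_R)<\infty$ by Lemma~\ref{lem_V}. If $|P|$ is sufficiently small, we obtain
\[
0<\int|\nabla\phi|^2\le C\eps\int_{B_{2R}}\frac{\phi^2}{|z|^2}.
\]
There is then a circle $|z|=\rho<2R$ on which $\phi\not\equiv0$ and $\int\phi_\theta^2\,d\theta\le C\eps\int\phi^2\,d\theta$. On this circle the oscillation of $\phi$ is at most $C\sqrt\eps\max|\phi|$. For small $\eps$, the function $\phi$ has no zero on the circle and so equals $w$ there. Its mean has modulus at least $\frac12\max|w|$, which contradicts \eqref{eq_mean}.
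\end{proof}

\begin{proposition}\label{prop_enclose}
No nodal domain of $w_Z$ meets both the axis and the near side.
\end{proposition}
\begin{proof}
Suppose that $P_0$ meets both. It contains a simple polygonal arc $\gamma_0$ that joins the axis to the near side and meets them only at its endpoints. The arc misses $Z$, since $w(Z)=0$. Together with the two segments from $Z$ to its endpoints, it bounds a closed Jordan region $\Omega_0\subset\Sigma$.

The set $\Omega_0\setminus\gamma_0$ is a neighborhood of $Z$ in $\Sigma$, and it is both open and closed in $\Sigma\setminus\gamma_0$. The compact set $F=\Omega_0\setminus P_0$ misses the far side. It contains every nodal domain other than $P_0$ that meets $\Omega_0$.

By Lemma~\ref{lem_signs}, one of these domains, say $P_1$, has the sign opposite to that of $P_0$. By Lemma~\ref{lem_sliding}(2), it meets the axis and the near side. The same construction gives an arc $\gamma_1\subset P_1$ and a region $\Omega_1\subset\Omega_0\setminus\gamma_0$. The connected set $P_0$ misses $\gamma_1$ and contains $\gamma_0$, so it misses $\Omega_1$.

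Continuing in this way, we obtain decreasing regions $\Omega_n$ and nodal domains $P_{n+1}\subset\Omega_n\setminus P_n$ with $P_n\cap\Omega_{n+1}=\emptyset$. These domains are distinct and lie in $F$, contrary to Lemma~\ref{lem_finite}.
\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{prop_unique}
Two billows with the same center and saddle values coincide.
\end{proposition}
\begin{proof}
Otherwise we are in the setting of this section. Let $d(y)=\overline u_1(y)-\overline u_2(y)$, with each mean taken over its own period. By \eqref{eq_far}, both $w_O-d$ and $w_S-d$ tend to zero uniformly as $y\to\infty$. At least one of three cases occurs.

\step{Case 1: $d\to0$.}
By Lemma~\ref{lem_signs}, some nodal domain of $w_O$ meets the side $x=0$. It misses the axis by Proposition~\ref{prop_enclose}. Lemma~\ref{lem_sliding}(1) shows that it is positive and meets the side $x=\ell$. By \eqref{eq_order}, a positive nodal domain of $w_S$ also meets that side. This domain misses the axis by Proposition~\ref{prop_enclose}, and its sign contradicts Lemma~\ref{lem_sliding}(1).

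\step{Case 2: $\liminf d<0$.}
Now $w_O<0$ on whole horizontal segments of $\Sigma$ at arbitrarily large heights. Every positive nodal domain of $w_O$ is therefore bounded. By Lemma~\ref{lem_sliding}(2) and Proposition~\ref{prop_enclose}, each of them meets the side $x=\ell$. Such domains exist by Lemma~\ref{lem_signs}.

If $s=0$, they also meet the axis by Lemma~\ref{lem_sliding}(1). Since then $w_S=w_O$, this contradicts Proposition~\ref{prop_enclose} for $Z=S$.

If $s>0$, then $w_S(O)>0$. Let $P$ be the nodal domain of $w_S$ that contains $O$. By Lemma~\ref{lem_signs}, it contains a point at which $w_O>0$. By \eqref{eq_order}, it contains the whole nodal domain of $w_O$ through that point. Thus $P$ meets both the axis and the side $x=\ell$, with the same contradiction.

\step{Case 3: $\limsup d>0$.}
Every negative nodal domain of $w_S$ is bounded, and as in Case 2 it meets the side $x=0$. If $s=0$, it also meets the axis. If $s>0$, then $w_O(S)<0$, and the nodal domain of $w_O$ through $S$ contains a negative nodal domain of $w_S$. In either event a nodal domain of $w_O$ meets the axis and the side $x=0$. This contradicts Proposition~\ref{prop_enclose} for $Z=O$.
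\end{proof}

\section{The global family and its ends}

It remains to prove continuous dependence on the two values and to identify the limits of small and large amplitude.

\subsection{Continuity and the neutral limit}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
The condition $M>M_*$ is necessary by Lemma~\ref{lem_basic}. Existence and uniqueness are Propositions~\ref{prop_existence} and~\ref{prop_unique}, and the values $(M,m)$ depend continuously on the billow.

Conversely, let $(M_n,m_n)\to(M,m)$ with $M>\max(m,M_*)$. The half-periods are bounded above by Corollary~\ref{cor_period} and away from zero by \eqref{eq_far}. Every subsequence therefore has a further subsequence with $\ell_n\to\ell>0$ and $u_n\to u$ in $C^1_{\loc}$. The symmetries and \eqref{eq_billow} pass to the limit. The nonnegative superharmonic function $-u_x$ is nonzero in $0<x<\ell$, so the level sets of $u$ are null. Hence $f(u_n)\to f(u)$ almost everywhere, and $(\ell,u)$ is a billow with values $(M,m)$. By uniqueness the whole sequence converges.
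\end{proof}

To determine the limiting period, we show that \eqref{eq_slope} is sharp by using the slope itself as a test function. Fan, Mao and Wang \cite{FMW} use this test to bound the depth of two-layer gravity waves from below.

\begin{proof}[Proof of Theorem~\ref{thm_ends}]
The first assertion follows from \eqref{eq_far}. For the second, let $(\ell_n,u_n)$ be billows with values $(M,m_n)$, where $m_n\uparrow M$, and put $k_n=\pi/\ell_n$. It suffices to argue along subsequences.

\step{Step 1. Convergence to the shear layer.}
By Corollary~\ref{cor_period} we may assume that $\ell_n\to\ell\in[0,\infty)$ and $u_n\to u$ in $C^1_{\loc}$. If $\ell=0$, then $u$ is independent of $x$. The same holds if $\ell>0$, because $-u_x$ is nonnegative and superharmonic in $0<x<\ell$ and vanishes on $y=0$. The limit is concave, with $-u''>0$ near zero, so it decreases strictly for $y>0$. Its level sets are null, so $-u''=f(u)$, and $u$ is the shear layer $u_0$.

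The convergence is uniform in $x$. For large $n$, the minimum principle also gives $-\partial_yu_n\ge c$ on $y\ge1$, with $c>0$ independent of $n$.

\step{Step 2. Convergence of the measures.}
Writing the level curves as graphs $y=\pm Y_n(x,h)$, we have $d\mu_n=d\mu_n^x(y)\,dx$, where
\[
\mu_n^x=\int_{h<u_n(x,0)}\frac{\delta_{Y_n(x,h)}+\delta_{-Y_n(x,h)}}{|\partial_yu_n(x,Y_n(x,h))|}\,d\nu(h).
\]
We claim that there are $\eps_n\to0$ such that, for all $x$ and all $\phi\in H^1(\R)$,
\begin{equation}\label{eq_measures}
\Big|\int\phi^2\,d\mu_n^x-\int\phi^2\,d\mu_0\Big|\le\eps_n\|\phi\|_{H^1(\R)}^2 .
\end{equation}
Fix a small $\eta>0$. The levels $h>M-\eta$ contribute the measure $f'(u_n)\,dy$ on $\{u_n(x,\cdot)>M-\eta\}$. Its mass is at most $CY_0(M-\eta)+o(1)$, by the Lipschitz hypothesis. The levels $h<-1/\eta$ contribute mass at most $C\nu((-\infty,-1/\eta))$, by Step 1. The same bounds hold for $\mu_0$, and they tend to zero with $\eta$. On the remaining compact range of levels, $Y_n$ and the denominators converge uniformly to those in \eqref{eq_mu0}. The embedding $H^1(\R)\subset C^{0,1/2}(\R)$ now gives \eqref{eq_measures}.

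\step{Step 3. The limiting wave number.}
By \eqref{eq_measures}, the form $\mathcal E_n(\phi)=\int|\nabla\phi|^2-\int\phi^2d\mu_n$ is continuous on $H^1_0((0,\ell_n)\times\R)$. It is nonnegative by Lemma~\ref{lem_slope}. Evaluating it at $\phi_0(y)\sin k_nx$, where $\phi_0$ is the minimizer in \eqref{eq_k0}, gives $k_n^2\ge k_0^2-o(1)$.

In the other direction, \eqref{eq_k0}, \eqref{eq_measures} and the Poincar\'e inequality in $x$ give
\begin{equation}\label{eq_lower}
\mathcal E_n(\phi)\ge\big(k_n^2-k_0^2-o(1)\big)\int\phi^2 ,
\end{equation}
with $o(1)$ independent of $\phi$. The slope $W=-\partial_xu_n$ is bounded by \eqref{eq_Gbounds}, and it vanishes on both sides of the strip. Let $\xi(y)$ equal one on $|y|\le R$ and vanish for $|y|\ge2R$, with $|\xi'|\le1/R$. Testing \eqref{eq_W}, where now $\sigma=0$, with $\xi^2W$ yields
\[
\mathcal E_n(\xi W)=\int W^2(\xi')^2\longrightarrow0\qquad(R\to\infty).
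\]
Since $W\not\equiv0$, inequality \eqref{eq_lower} gives $k_n^2\le k_0^2+o(1)$. Thus $k_n\to k_0$.
\end{proof}

\subsection{The row of uniform vortices}

\begin{proof}[Proof of Theorem~\ref{thm_patch}]
Theorem~\ref{thm_main} gives the curve. Different values of $m$ are not related by scaling, since $m/M$ is invariant.

\step{Step 1. The shape of the vortex region.}
By \eqref{eq_hopf}, $D_m=\{|y|<h(x)\}$, where $h$ is even, periodic, and strictly decreasing on the part of $[0,\ell]$ where it is positive. If $m>0$, then $h(\ell)>0$. If $m=0$, the first zero of $h$ is at $x=\ell$. If $m<0$, it lies in $(0,\ell)$. The gradient of $u$ does not vanish on $\partial D_m$, except at the saddles when $m=0$. At those points Proposition~\ref{prop_corner} applies with $j=1$. This proves (2)--(4).

\step{Step 2. The flat layer.}
The shear layer is $1-y^2/2$ for $|y|\le\sqrt2$, and $\mu_0=(\delta_{\sqrt2}+\delta_{-\sqrt2})/\sqrt2$. The minimizer in \eqref{eq_k0} is proportional to $e^{-k_0|y-\sqrt2|}+e^{-k_0|y+\sqrt2|}$. The jump of its derivative at $y=\sqrt2$ gives $\kappa=1+e^{-\kappa}$ for $\kappa=2\sqrt2\,k_0$. Theorem~\ref{thm_ends} now gives (1).

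\step{Step 3. The point vortices.}
Let $m_n\to-\infty$, so that $\ell_n\to\infty$, and let $u$ be a $C^1_{\loc}$ limit of a subsequence. By Proposition~\ref{prop_long}, $u\to-\infty$ at infinity. The nonnegative superharmonic functions $-u_x$ on $x>0$ and $-u_y$ on $y>0$ are therefore positive. It follows that $D=\{u>0\}$ is a bounded $C^1$ Jordan domain, that $-\Delta u=\mathbf 1_D$, and that the central patches converge to $D$.

The difference between $u$ and the logarithmic potential of $D$ is harmonic in $\R^2$ and bounded above by $C\log(2+|z|)$. It is therefore constant. Integrating by parts and then symmetrizing the double integral gives
\[
2\int_Du=-\int_Dz\cdot\nabla u=\frac1{2\pi}\int_D\int_D\frac{z\cdot(z-\zeta)}{|z-\zeta|^2}\,dA(\zeta)\,dA(z)=\frac{|D|^2}{4\pi}.
\]
We combine this Pohozaev identity with an isoperimetric inequality, following Lions \cite{Lions}. Saint-Venant's inequality \cite{PolyaSzego} states that the solution of $-\Delta u=1$ in a bounded simply connected domain $D$ with zero boundary values satisfies $\int_Du\le|D|^2/(8\pi)$, with equality only for a disk. Thus $D$ is a disk centered at the origin, and its radius is $2$ because $u(0,0)=1$. The limit does not depend on the subsequence. After division by the period, the diameter of each patch tends to zero, which proves (5).
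\end{proof}

\begin{remark}
For uniform vorticity, the conditions on the streamfunction follow from conditions on the shape. Let $D=\{|y|<h(x)\}$, where $h\ge0$ is continuous, even, $2\ell$-periodic, nonconstant, and nonincreasing on $[0,\ell]$. Suppose that $D$ is steady, in the sense that $\G\mathbf 1_D$ equals a constant $c$ on $\partial D$. By Lemma~\ref{lem_potential} and the strong minimum principle, $u=\G\mathbf 1_D-c$ is strictly decreasing in both variables on $\Sigma_\ell$. Hence $D=\{u>0\}$, and $D$ is a dilate of exactly one $D_m$.
\end{remark}

Our uniqueness statement concerns the class of Definition~\ref{def_billow}. It does not exclude asymmetric rows, or rows with several unequal vortices in each period. We also make no claim that the ratio of the vortex area to the squared period is monotone along the curve of Theorem~\ref{thm_patch}.

\begin{thebibliography}{99}\small

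\bibitem{ASW} J.~Andersson, H.~Shahgholian and G.~S. Weiss, \emph{Uniform regularity close to cross singularities in an unstable free boundary problem}, Comm. Math. Phys. 296 (2010), 251--270.

\bibitem{AW} J.~Andersson and G.~S. Weiss, \emph{Cross-shaped and degenerate singularities in an unstable elliptic free boundary problem}, J. Differential Equations 228 (2006), 633--640.

\bibitem{BN} H.~Berestycki and L.~Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. 22 (1991), 1--37.

\bibitem{CJS} K.~Choi, I.-J. Jeong and Y.-J. Sim, \emph{On existence of Sadovskii vortex patch: a touching pair of symmetric counter-rotating uniform vortices}, Ann. PDE 11 (2025).

\bibitem{DGP} L.~Damascelli, M.~Grossi and F.~Pacella, \emph{Qualitative properties of positive solutions of semilinear elliptic equations in symmetric domains via the maximum principle}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999), 631--652.

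\bibitem{EGLX} A.~Eremenko, C.~Gui, Q.~Li and L.~Xu, \emph{Rigidity results on Liouville equation}, arXiv:2207.05587.

\bibitem{FMW} Y.~Fan, Y.~Mao and Q.~Wang, \emph{Bifurcation and nodal structure of periodic gravity waves with a density jump}, arXiv:2611.35781.

\bibitem{Garcia} C.~Garc\'ia, \emph{K\'arm\'an vortex street in incompressible fluid models}, Nonlinearity 33 (2020), 1625--1676.

\bibitem{GH} C.~Garc\'ia and S.~V. Haziot, \emph{Global bifurcation for corotating and counter-rotating vortex pairs}, Comm. Math. Phys. 402 (2023), 1167--1204.

\bibitem{HMW} Z.~Hassainia, N.~Masmoudi and M.~H. Wheeler, \emph{Global bifurcation of rotating vortex patches}, Comm. Pure Appl. Math. 73 (2020), 1933--1980.

\bibitem{HT} D.~Huang and J.~Tong, \emph{Steady contiguous vortex-patch dipole solutions of the 2D incompressible Euler equation}, Arch. Ration. Mech. Anal. 249 (2025).

\bibitem{HTZ} D.~Huang, J.~Tong and X.~Zheng, \emph{Uniformly rotating vortex patches with 90-degree corners}, arXiv:2608.13134.

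\bibitem{LinZeng} Z.~Lin and C.~Zeng, \emph{Inviscid dynamical structures near Couette flow}, Arch. Ration. Mech. Anal. 200 (2011), 1075--1097.

\bibitem{Lions} P.-L. Lions, \emph{Two geometrical properties of solutions of semilinear problems}, Applicable Anal. 12 (1981), 267--272.

\bibitem{OW} V.~N. Oikonomou and S.~Walsh, \emph{Global bifurcation of hollow vortex streets}, arXiv:2512.19619.

\bibitem{Overman} E.~A. Overman II, \emph{Steady-state solutions of the Euler equations in two dimensions II. Local analysis of limiting V-states}, SIAM J. Appl. Math. 46 (1986), 765--800.

\bibitem{PW} R.~T. Pierrehumbert and S.~E. Widnall, \emph{The structure of organized vortices in a free shear layer}, J. Fluid Mech. 102 (1981), 301--313.

\bibitem{PolyaSzego} G.~P\'olya and G.~Szeg\H{o}, \emph{Isoperimetric Inequalities in Mathematical Physics}, Princeton University Press, 1951.

\bibitem{Rayleigh} Lord Rayleigh, \emph{On the stability, or instability, of certain fluid motions}, Proc. London Math. Soc. 11 (1880), 57--70.

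\bibitem{SS} P.~G. Saffman and R.~Szeto, \emph{Structure of a linear array of uniform vortices}, Stud. Appl. Math. 65 (1981), 223--248.

\bibitem{Sawyer} E.~T. Sawyer, \emph{Unique continuation for Schr\"odinger operators in dimension three or less}, Ann. Inst. Fourier 34 (1984), no.~3, 189--200.

\bibitem{Stuart} J.~T. Stuart, \emph{On finite amplitude oscillations in laminar mixing layers}, J. Fluid Mech. 29 (1967), 417--440.

\end{thebibliography}
\end{document}
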